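# The schematic and analytic local Langlands categories via specialization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gleason, Hamann, Ivanov, Lourenço and Zou proved that, for torsion coefficients, Zhu's category of sheaves on the stack of $G$-isocrystals is equivalent to the category of étale sheaves on $\mathrm{Bun}_G$. We give a short proof of this theorem and of its compatibility with the Newton strata. Our equivalence is a pullback along a specialization map, so it is also symmetric monoidal.

## 1. Introduction

### 1.1. Soft introduction

The representation categories of the groups $G_b(E)$, for $b$ in the Kottwitz set $B(G)$, can be glued in two ways. Fargues and Scholze [FS21] glue them on $\mathrm{Bun}_G$, and Zhu [Zhu25] glues them on the stack of isocrystals $\mathfrak B(G)$. The main theorem of [GHILZ26] says that the two results agree.

The functor of [GHILZ26] dualizes a sheaf, analytifies it on bounded stacks of shtukas, and pushes it to $\mathrm{Bun}_G$ with compact supports. Its definition needs the representability theorem of [Gle26] and a theory of analytification for six-functor formalisms on stacks. Its study needs analytic placid base change and the henselianity of kimberlites.

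We replace the pushforward by a pullback. For a perfect prestack $X$, put
$$X^\natural(R,R^+)=X(R^\circ/R^{\circ\circ}).$$
For example, $(\mathbb A^1)^\natural$ is the closed unit disc modulo the open one, so the origin has become open. We show that $!$-sheaves on $X$ give ordinary étale sheaves on $X^\natural$. We also show that $\mathrm{Bun}_G$ maps to $\mathfrak B(G)^\natural$, up to sheafification, with contractible fibres. The theorem follows from these two facts.

Several ingredients come from earlier work.

- The functor $X^\natural$ is a variant of a sheaf of Heuer [Heu21, §5], which Gleason uses as the target of specialization maps [Gle24, §4.4].
- The same formula defines Qin's arithmetic de Rham stack [Qin26], which carries $p$-adic coefficients (compare [DA26]). Qin proves h-hyperdescent for it and shows that it exchanges étale and proper maps. Section 3 uses $\ell$-adic counterparts of both phenomena.
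- The description of bundles by Frobenius modules near the crystalline point goes back to Fargues and Fontaine [FF18, Chapter 11]; for families, compare [PR24, §2.1].
- Gleason, Ivanov and Zillinger [GIZ25] and Zhang [Zha23] showed that every bundle extends to that point v-locally. We deduce this from the case of a field, following their idea of using the Beauville–Laszlo uniformization.

### 1.2. Technical introduction

Let $E$ be a non-Archimedean local field with uniformizer $\pi$ and residue field $\mathbb F_q$ of characteristic $p$. Put $k=\overline{\mathbb F}_q$. Let $G$ be a connected reductive group over $E$, and let $\Lambda$ be a commutative ring killed by a power of a prime $\ell\ne p$.

**Zhu's construction.** Let $S$ be a perfect affine $k$-scheme. The category $\mathcal D_{\rm cons}(S)$ of constructible complexes is generated under shifts, cones and retracts by the sheaves $u_!\Lambda$, for $u:U\to S$ affine étale. Set
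$$\mathrm{Shv}^!(S)=\mathrm{Ind}\big(\mathcal D_{\rm cons}(S)^{\rm op}\big),$$
and write $[K]$ for the object given by $K\in\mathcal D_{\rm cons}(S)$. Thus
$$\mathrm{Hom}([K],[L])=\mathrm{Hom}(L,K),\qquad f^![K]=[f^*K],\qquad [K]\otimes^![L]=[K\otimes L].$$
The unit is $\omega_S=[\Lambda]$. For a prestack $X$, set $\mathrm{Shv}^!(X)=\lim_{S\to X}\mathrm{Shv}^!(S)$. Zhu's category is $\mathrm{Shv}^!(\mathfrak B(G))$, where $\mathfrak B(G)=LG/\mathrm{Ad}_\varphi LG$ is the étale quotient.

**Fargues–Scholze's construction.** Let $\mathrm{Std}$ be the category of strictly totally disconnected perfectoid spaces over $k$. For a presheaf $X$ on $\mathrm{Std}$, set
$$\mathcal D(X)=\lim_{T\to X}\mathcal D(T_{\text{ét}},\Lambda).$$
The category of Fargues and Scholze is $\mathcal D(\mathrm{Bun}_G)$.

**Theorem 1.2.1.** *There is a $\Lambda$-linear symmetric monoidal equivalence*
$$\Psi:\mathrm{Shv}^!(\mathfrak B(G))\xrightarrow{\ \simeq\ }\mathcal D(\mathrm{Bun}_G).$$

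**Finer properties.** A subset of $B(G)$ is *closed* if it is downward closed for the usual order. It is *finite convex* if it is a difference of two finite closed subsets. For $V\subseteq W$ we write $i:\mathfrak B(G)_V\to\mathfrak B(G)_W$ and $j:\mathrm{Bun}_G^V\to\mathrm{Bun}_G^W$ for the inclusions of the corresponding unions of strata.

**Theorem 1.2.2.** *For each finite convex $V$ there is an equivalence $\Psi_V:\mathrm{Shv}^!(\mathfrak B(G)_V)\to\mathcal D(\mathrm{Bun}_G^V)$. Put $\Psi_{B(G)}=\Psi$.*

1. *Let $V\subseteq W$, with $W$ finite convex or equal to $B(G)$. Then $\Psi_V\, i^!\simeq j^*\,\Psi_W$, coherently in $V$ and $W$, and $\Psi_W\, i_*\simeq j_!\,\Psi_V$. Hence the equivalences match the chains of adjoints*
$$i_!\dashv i^!\dashv i_\flat\ \text{ with }\ j_\sharp\dashv j^*\dashv j_*,\qquad i^*\dashv i_*\dashv i^\sharp\ \text{ with }\ j^\flat\dashv j_!\dashv j^!.$$
2. *For $V=\{b\}$, the functor $\Psi_b$ is the identity of $\mathrm{Rep}(G_b(E))$ under the standard identifications.*

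In [GHILZ26] these statements are proved for quasi-split $G$, without monoidality, and with (2) holding up to a character that is expected to be trivial. Our equivalence is constructed differently from theirs, and we do not claim that the two functors are isomorphic.

### 1.3. Construction of $\Psi$

In §3 we define, for every prestack $X$, a functor
$$\Theta_X:\mathrm{Shv}^!(X)\to\mathcal D(X^\natural)$$
that turns $!$-pullback into $*$-pullback. In §4 we show that $\mathrm{Bun}_G$ is the v-sheafification of $\mathcal X=G(\mathcal R)/\mathrm{Ad}_\varphi G(\mathcal R)$, where $\mathcal R$ is a ring of germs at the crystalline point. Evaluation at that point gives a map $\mathrm{sp}:\mathcal X\to\mathfrak B(G)^\natural$. We put $\Psi=\mathrm{sp}^*\circ\Theta_{\mathfrak B(G)}$.

### 1.4. Why is $\Psi$ an equivalence?

The ring $\mathcal R$ is henselian along the kernel of evaluation, and multiplication by Teichmüller lifts contracts this kernel. So $\mathrm{sp}^*$ is fully faithful.

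The functor $\Theta$ is fully faithful on bounded below objects. This reduces to the fact that an affine scheme $S$ and the v-sheaf $(R,R^+)\mapsto S(R^\circ)$ have the same cohomology.

Finally, a pullback commutes with restriction to strata. So $\Psi$ matches the standard compact generators.

No result of [GHILZ26], [GIZ25] or [Gle26] is used. Besides standard étale cohomology and the basic geometry of the curve and of affine Grassmannians, the inputs are Theorems 2.1.1, 2.2.1, 4.2.2, 5.1.1 and 5.2.1. The last two describe each of the two categories separately, and [GHILZ26] relies on them as well.

## Notation

Categories are $\infty$-categories, and $\mathrm{Hom}$ and pushforwards are derived. Schemes and affine spaces over $k$ are perfect, and "pfp" means perfectly finitely presented. A *prestack* is a presheaf of anima on affine schemes over $k$. A *presheaf* is a presheaf of anima on $\mathrm{Std}$. Size issues are handled by a cutoff cardinal, as in [Sch17, §4].

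We write $\mathbb W$ for the $O_E$-Witt vectors, $\varphi$ for their Frobenius, and $LG(A)=G(\mathbb W(A)[1/\pi])$. For a perfectoid ring $R$ over $k$ we put $\bar R=R^\circ/R^{\circ\circ}$. The pair $(R^\circ,R^{\circ\circ})$ is henselian. The field $C_0$ is the tilt of a completed algebraic closure of $\breve E$, and $\mathbb B$ is the closed unit disc, $\mathbb B(R,R^+)=R^+$.

The functor $\mathrm{Shv}^!$ satisfies étale descent [Zhu25, Proposition 10.74]. A representable pfp map $f$ has a pushforward $f_*$ that preserves colimits and commutes with $!$-pullback. On schemes it is given by $f_*[K]=[f_!K]$, and it is fully faithful for immersions [Zhu25, §10.4].

# Part I. Formalism and generalities

## 2. Presheaves on strictly totally disconnected spaces

**Soft preamble.** The covers we meet split over strictly totally disconnected spaces. We can therefore work with presheaves throughout.

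**Technical preamble.** §2.1 gives a criterion for a pullback to be fully faithful. §2.2 introduces the functors $\dagger$ and $\natural$.

### 2.1. Étale sheaves

By definition, $\mathcal D$ takes colimits of presheaves to limits.

**Theorem 2.1.1** ([Sch17, §§14 and 17, Theorems 19.5 and 24.1]).

1. *On small v-stacks, $\mathcal D$ agrees with $\mathcal D_{\text{ét}}(-,\Lambda)$. It inverts monomorphisms of presheaves that are v-locally surjective. Isomorphisms in $\mathcal D(X)$ are detected on geometric points $\mathrm{Spa}(C,C^+)\to X$.*
2. *Pullback $\mathcal D(X)\to\mathcal D(X\times Y)$ is fully faithful for $Y=\mathbb B$ and for $Y=\mathrm{Spa}\,C_0$.*
3. *On bounded below complexes, pushforward along a qcqs map of small v-stacks commutes with base change.*

Call a presheaf of groups $\mathcal N$ *contractible* if there is a map of presheaves of sets $\mathbb B\times\mathcal N\to\mathcal N$ that is the identity at $1\in\mathbb B$ and is constant with value the unit at $0\in\mathbb B$.

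**Lemma 2.1.2.** *Let $Y\to X$ be a map of presheaves of sets. Suppose that a contractible $\mathcal N$ acts freely on $Y$, with $Y(T)/\mathcal N(T)=X(T)$ for all $T$. Then $\mathcal D(X)\to\mathcal D(Y)$ is fully faithful.*

*Proof.* The functor is the limit over $T\to X$ of the pullbacks along $Y\times_XT\cong\mathcal N\times T\to T$. So it suffices to treat these.

Fix $A,A'\in\mathcal D(T)$ and put $h(Z)=\mathrm{Hom}_{Z\times T}(A,A')$. By Theorem 2.1.1(2), $h$ inverts the projection $\mathbb B\times\mathcal N\to\mathcal N$. Hence its sections $0$ and $1$ induce homotopic maps. So $\mathcal N\to *\to\mathcal N$ induces the identity of $h(\mathcal N)$, and $h(*)\to h(\mathcal N)$ is an isomorphism. ∎

### 2.2. On $\dagger$ and $\natural$

For a prestack $X$, define presheaves by $X^\dagger(R,R^+)=X(R^\circ)$ and $X^\natural(R,R^+)=X(\bar R)$. Reduction gives a map $X^\dagger\to X^\natural$. Both constructions commute with limits and colimits.

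If $S=\mathrm{Spec}\,A$, then $S^\dagger$ is a v-sheaf, and $S^\dagger\times\mathrm{Spa}\,C_0$ is an affinoid perfectoid space with ring of functions $A\hat\otimes_kC_0$. In particular, $\dagger$ takes maps of affine schemes to qcqs maps.

The next statement is the v-sheaf form of Huber's comparison between the special and generic fibres of a formal scheme.

**Theorem 2.2.1** ([GL24, Lemma 4.1 and Proposition 4.2]). *For $S$ affine, pullback $R\Gamma(S,\Lambda)\to R\Gamma(S^\dagger,\Lambda)$ is an isomorphism.*

Let $T=\mathrm{Spa}(R,R^+)\in\mathrm{Std}$, and let $P$ be the profinite set $\pi_0(T)$. A clopen subset $Q\subseteq P$ gives direct factors $R_Q$ of $R$ and $\bar R_Q$ of $\bar R$. The component of $T$ at $x\in P$ is $\mathrm{Spa}(C_x,C_x^+)$, with $C_x$ algebraically closed. Let $\kappa_x$ be the residue field of $O_{C_x}$, and let $\eta_x:\mathrm{Spec}\,\kappa_x\to\mathrm{Spec}\,\bar R$ be the natural map.

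**Lemma 2.2.2.**

1. *The ring $O_x=\mathrm{colim}_{Q\ni x}\bar R_Q$ is a valuation ring with fraction field $\kappa_x$. In particular, $\bar R\to\prod_x\kappa_x$ is injective.*
2. *Let $Y\to S$ be a pfp map of affine schemes. Suppose that it is surjective on points with values in every valuation ring with algebraically closed fraction field. Then $Y(\bar R)\to S(\bar R)$ is surjective.*

*Proof.* An element of $R_Q^\circ$ that is topologically nilpotent at $x$ is so on a clopen neighbourhood of $x$. Hence $O_x\subseteq\kappa_x$. Since $C_x^+$ is the completion of $\mathrm{colim}\,R_Q^+$, the ring $O_x$ contains the valuation ring $C_x^+/C_x^{\circ\circ}$ of $\kappa_x$. This proves (1).

In (2), a point of $S(\bar R)$ lifts over each $O_x$. By finite presentation it lifts over some $\bar R_Q$ with $x\in Q$. We conclude by choosing a finite clopen partition of $P$ that refines these $Q$. ∎

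The maps in (2) are the h-covers, and they include étale covers. So $\natural$ takes an étale covering sieve to a v-locally surjective monomorphism. It follows that $X\mapsto\mathcal D(X^\natural)$, like $\mathrm{Shv}^!$, inverts étale sheafification and takes colimits of étale stacks to limits.

## 3. Cosheaves and analytification

**Soft preamble.** We turn an object of $\mathrm{Shv}^!(X)$ into an étale sheaf on $X^\natural$ whose stalks are its $!$-stalks. The group $G$ plays no role here.

**Technical preamble.** §3.1 defines $\Theta$. §3.2 computes the global sections of $\Theta F$, and §3.3 deduces full faithfulness.

### 3.1. The functor $\Theta$

Keep the notation of §2.2, and let $r:\mathrm{Spec}\,\bar R\to P$ be the projection. The derived category $\mathcal D(P)$ of sheaves of $\Lambda$-modules on $P$ is the ind-completion of its dualizable objects. So $K\mapsto[r^*K^\vee]$ extends to a $\Lambda$-linear symmetric monoidal functor
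$$e_T:\mathcal D(P)\to\mathrm{Shv}^!(\mathrm{Spec}\,\bar R),$$
natural in $T$. It preserves compact objects, so its right adjoint $\theta_T$ preserves colimits and is $\Lambda$-linear. Explicitly,
$$\theta_T(F)(Q)=\mathrm{Hom}(\omega,F|_{\mathrm{Spec}\,\bar R_Q}).$$
If $T$ is a geometric point, then $e_T$ and $\theta_T$ are the identity of $\mathrm{Mod}_\Lambda$.

**Lemma 3.1.1.** *For $x\in P$, the base change map $\theta_T(F)_x\to\eta_x^!F$ is an isomorphism. The functors $\theta_T$ are symmetric monoidal and commute with pullback along maps in $\mathrm{Std}$.*

*Proof.* Both sides of the first map preserve colimits, so we may take $F=[u_!\Lambda]$ with $u:U\to\mathrm{Spec}\,\bar R$ affine étale. The map is then
$$R\Gamma(U_{O_x},\Lambda)\to R\Gamma(U_{\kappa_x},\Lambda).$$
All strict henselizations of $O_x$ have the algebraically closed fraction field $\kappa_x$. Hence $\Lambda=\eta_{x*}\Lambda$ on $\mathrm{Spec}\,O_x$, and the map is an isomorphism.

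It follows that the base change maps for $T'\to T$, and the maps making $\theta_T$ lax symmetric monoidal, are isomorphisms on stalks. ∎

By passage to right adjoints [HA, Corollary 4.7.4.18 and §7.3.2], the $\theta_T$ form a natural transformation. Composing with pullback along $|T|\to P$, we obtain for each prestack $X$ a functor
$$\Theta_X:\mathrm{Shv}^!(X)\to\lim_{T\to X^\natural}\mathrm{Shv}^!(\mathrm{Spec}\,\bar R)\xrightarrow{\ \theta\ }\lim_{T\to X^\natural}\mathcal D(\pi_0T)\to\mathcal D(X^\natural).$$
It is $\Lambda$-linear, symmetric monoidal, colimit preserving and natural in $X$. We also write $\Theta F$ for the pullback of $\Theta_XF$ to $X^\dagger$.

For $S$ affine, a geometric point $y:\mathrm{Spa}(C,C^+)\to S^\natural$ is the same as a point $s$ of $S$ with values in the residue field of $O_C$. By construction,
$$y^*\Theta[K]\ \text{ is the constant complex }\ (K_s)^\vee.\tag{3.1}$$

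### 3.2. Global sections

**Definition 3.2.1.** An object $F\in\mathrm{Shv}^!(X)$ is *bounded below* if, for each affine $S\to X$, there is an integer $m$ such that $F|_S$ is a filtered colimit of objects $[K_i]$ with all $K_i$ in degrees $\le m$.

An affine scheme is *elementary* if it has the form $S'\times\mathbb A^I$, with $S'$ pfp over $k$ and $I$ countable.

An affine scheme that is pfp over an elementary scheme is elementary, because its equations involve only finitely many coordinates.

**Proposition 3.2.2.** *Let $S$ be elementary and let $F\in\mathrm{Shv}^!(S)$ be bounded below. Then $\Theta$ induces an isomorphism*
$$\mathrm{Hom}(\omega_S,F)\to R\Gamma(S^\natural,\Theta F).$$

*Proof.* **Step 1: for any affine $S$, the composite $\mathrm{Hom}(\omega_S,F)\to R\Gamma(S^\dagger,\Theta F)$ is an isomorphism.**

For $F=\omega_S$, the composite is the map of Theorem 2.2.1. Indeed, for $T\to S^\dagger$, both maps to $R\Gamma(T,\Lambda)=C^0(P,\Lambda)$ factor naturally through $R\Gamma(\mathrm{Spec}\,R^\circ,\Lambda)$. By Gabber's affine base change theorem [Sta, 09ZI] and Lemma 3.1.1, this complex is $R\Gamma(\mathrm{Spec}\,\bar R,\Lambda)=C^0(P,\Lambda)$, placed in degree $0$. Both maps are the identity on it.

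Next let $F=[u_!\Lambda]$, with $u:U\to S$ affine étale. The unit $\Lambda\to u^*u_!\Lambda$ gives a map $u^!F\to\omega_U$, and hence a map
$$\Theta F\to u^\dagger_*\Lambda.$$
By Hensel's lemma, the fibre of $u^\dagger$ over a geometric point with reduction $s$ is a disjoint union of copies of that point, indexed by the finite set $U_s$. By Theorem 2.1.1(3) and (3.1), our map is given there by the isomorphism $\Lambda[U_s]^\vee\to\Lambda^{U_s}$. So it is an isomorphism. The claim for $F$ now reads $R\Gamma(U,\Lambda)\simeq R\Gamma(U^\dagger,\Lambda)$, which is the previous case.

The claim follows for every $[K]$ by taking shifts, cones and retracts.

Finally, let $F=\mathrm{colim}[K_i]$ with the $K_i$ in degrees $\le m$. By (3.1), all $\Theta[K_i]$ lie in degrees $\ge-m$. By Theorem 2.1.1(2), the cohomology of $S^\dagger$ can be computed on the affinoid perfectoid space $S^\dagger\times\mathrm{Spa}\,C_0$. So it commutes with filtered colimits that are uniformly bounded below. Since $\omega_S$ is compact, the claim follows for $F$.

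**Step 2: $S$ is étale over some $\mathbb A^I$.**

Hensel's lemma gives $S(R^\circ)=S(\bar R)\times_{\bar R^I}(R^\circ)^I$. Thus $S^\natural$ is the quotient of $S^\dagger$ by a free action of the presheaf $(R^{\circ\circ})^I$, which is contracted by $(t,x)\mapsto tx$. Lemma 2.1.2 gives $R\Gamma(S^\natural,\Theta F)=R\Gamma(S^\dagger,\Theta F)$, and Step 1 applies.

**Step 3: $S=S'\times\mathbb A^I$ is arbitrary.**

Every affine pfp scheme has an h-cover by a finite disjoint union of affine schemes that are étale over affine spaces. To see this, take smooth alterations of its irreducible components [dJ96, Theorem 4.1], and then take Zariski covers. Applying this to successive matching objects gives an h-hypercover $S'_\bullet\to S'$ with terms of this kind.

Put $S_\bullet=S'_\bullet\times\mathbb A^I$. By Step 2, the proposition holds for each $S_n$. It remains to check that both sides satisfy descent along $S_\bullet\to S$.

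By Lemma 2.2.2(2), $S_\bullet(\bar R)\to S(\bar R)$ is a trivial Kan fibration. Hence $S^\natural=\mathrm{colim}\,S_n^\natural$ as presheaves, which settles the right side.

For $F=[u_!\Lambda]$, descent for the left side is cohomological descent for $R\Gamma(U,\Lambda)$ along an h-hypercover; see for example [BM21, Theorem 5.4]. It follows for every $[K]$. It passes to $\mathrm{colim}[K_i]$ because the complexes $\mathrm{Hom}(K_i|_{S_n},\Lambda)$ all lie in degrees $\ge-m$, so that totalization commutes with the colimit. ∎

### 3.3. Full faithfulness

Call a prestack $X$ *good* if
$$\mathrm{Hom}(F',F)\to\mathrm{Hom}(\Theta_XF',\Theta_XF)\tag{3.2}$$
is an isomorphism for all $F',F\in\mathrm{Shv}^!(X)$ with $F$ bounded below.

**Theorem 3.3.1.** *Elementary schemes are good. A colimit of good étale stacks, formed in étale stacks, is good.*

*Proof.* Both sides of (3.2) take colimits in $X$ to limits, which gives the second statement.

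Let $S$ be elementary. Both sides of (3.2) also take colimits in $F'$ to limits, so it suffices to test on generators. By Zariski's main theorem, each $u_!\Lambda$ is the fibre of a map between two sheaves of the form $f_*\Lambda$, with $f:Z\to S$ finite and pfp. We may therefore take $F'=[f_*\Lambda]$.

The counit $f^*f_*\Lambda\to\Lambda$ gives a map $\epsilon:\omega_Z\to f^!F'$. It induces an isomorphism
$$\mathrm{Hom}(F',F)\simeq\mathrm{Hom}(\omega_Z,f^!F).$$
For $F=[K]$ this is the adjunction $f^*\dashv f_*$, and both sides preserve colimits in $F$.

We claim that $\Theta(\epsilon)$ likewise induces, for all $A\in\mathcal D(S^\natural)$, an isomorphism
$$\mathrm{Hom}(\Theta F',A)\simeq R\Gamma(Z^\natural,A).\tag{3.3}$$
Granting this, (3.2) is the map of Proposition 3.2.2 for $Z$ and $f^!F$, and we are done.

It suffices to prove (3.3) after base change to each $T\to S^\natural$. Let $\mathcal Z$ be the sheaf of sets on $P=\pi_0T$ given by
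$$\mathcal Z(Q)=\mathrm{Hom}_S(\mathrm{Spec}\,\bar R_Q,Z).$$
Its stalk at $x$ is the set of lifts of $\mathrm{Spec}\,O_x\to S$ to $Z$. By the valuative criterion, this is the finite set $Z_s$, where $s$ is the geometric point of $S$ given by $\eta_x$. This set does not change under extension of $\kappa_x$. So the formation of $\mathcal Z$ commutes with pullback along any $T'\to T$.

Thus $Z^\natural\times_{S^\natural}T$ is represented by the pullback to $T$ of the étalé space of $\mathcal Z$. This is a local isomorphism $v:T_{\mathcal Z}\to T$, so $R\Gamma(T_{\mathcal Z},A)=\mathrm{Hom}(v_!\Lambda,A)$. By (3.1), the map $v_!\Lambda\to\Theta F'|_T$ induced by $\epsilon$ is given on stalks by evaluation, $\Lambda[Z_s]\to(\Lambda^{Z_s})^\vee$. It is an isomorphism, which proves (3.3). ∎

# Part II. The argument

## 4. Constructing the functor

Fix a parahoric model $\mathcal G$ of $G$ and a closed embedding $\mathcal G\subseteq\mathrm{SL}_n$ over $O_E$. Then $\mathcal G$ is closed in the scheme of matrices $M_n$. These choices are used only in proofs.

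### 4.1. Germs at infinity

Let $T=\mathrm{Spa}(R,R^+)$ be affinoid perfectoid over $k$. Choose a pseudo-uniformizer $\varpi$, and normalize all rank one points by $|\varpi|=q^{-1}$. Write $|\cdot|$ for the resulting spectral norm on $R$. For $s\in q^{\mathbb Z}$, put
$$\Big\|\sum_i[x_i]\pi^i\Big\|_s=\sup_i|x_i|^sq^{-i}.$$
These norms are submultiplicative, and $\|\varphi x\|_s=\|x\|_{qs}$.

Let $\mathcal Y_{[0,\infty)}=\mathrm{Spa}\,\mathbb W(R^+)\setminus V([\varpi])$, with its rational subsets $\mathcal Y_{[a,b]}=\{|\pi|^b\le|[\varpi]|\le|\pi|^a\}$. Other intervals denote the corresponding unions. The Fargues–Fontaine curve is $X_T=\mathcal Y_{(0,\infty)}/\varphi^{\mathbb Z}$. We use two standard descriptions of functions ([KL15, §5], [FS21, §II.1]).

- The ring $\mathcal O(\mathcal Y_{[s,s]})$ is the completion of $\mathbb W(R^\circ)[1/\pi[\varpi]]$ for $\|\cdot\|_s$.
- The ring $\mathcal O(\mathcal Y_{[0,s]})$ consists of the series $\sum_{i\ge0}[x_i]\pi^i\in\mathbb W(R)$ with $|x_i|^sq^{-i}\to0$. It is complete for $\|\cdot\|_s$.

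Let $B_s^+$ be the completion of $\mathbb W(R^\circ)[1/\pi]$ for $\|\cdot\|_s$. On this ring $\|\cdot\|_{s'}\le\|\cdot\|_s$ for $s'\ge s$, so $B_s^+$ is a subring of $\mathcal O(\mathcal Y_{[s,\infty)})$. Define
$$\mathcal R(T)=\mathrm{colim}_{s\to\infty}B_s^+.$$
Changing $\varpi$ gives a cofinal system of norms. So $\mathcal R$ is a presheaf of $\breve E$-algebras with Frobenius.

**Lemma 4.1.1.** *Reduction extends to a $\varphi$-equivariant surjection $\mathcal R(T)\to\mathbb W(\bar R)[1/\pi]$. If $J(T)$ is its kernel, then $(\mathcal R(T),J(T))$ is a henselian pair.*

*Proof.* For $x\in\mathbb W(R^\circ)[1/\pi]$, the norms $\|x\|_s$ decrease to the $\pi$-adic norm of the reduction $\bar x$. So reduction extends to each $B_s^+$, and the same formula holds there by approximation. The map is surjective, and
$$J(T)=\{x:\|x\|_s\to0\text{ as }s\to\infty\}.$$
Hence any finitely many elements of $J(T)$ have norm less than $1$ in some Banach ring $B_s^+$.

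It follows that $1+J(T)$ consists of units. Moreover, for $a_i\in J(T)$, Newton's method starting at $1$ gives a root of $t^m(t-1)+a_mt^m+\dots+a_0$ in $1+J(T)$. This is the criterion [Sta, 09XI]. ∎

Call a function $x$ on $\mathcal Y_{[s,\infty)}$ *moderate* if there is a constant $c$ with $\|x\|_{q^ms}\le c^{m+1}$ for all $m\ge0$.

**Lemma 4.1.2.**

1. *A function on $\mathcal Y_{[0,\infty)}$ that is moderate on $\mathcal Y_{[s,\infty)}$ lies in $\mathbb W(R^\circ)$.*
2. *A moderate function on $\mathcal Y_{[s,\infty)}$ lies in $B_s^+$.*

*Proof.* In (1), write $x=\sum_{i\ge0}[x_i]\pi^i$. Then $|x_i|^{q^ms}\le q^ic^{m+1}$ for all $m$, so $|x_i|\le1$.

In (2), multiply by a power of $\pi$ so that $\|x\|_s\le1$. On $\mathcal Y_{[s,s]}$, write $x$ as a convergent sum of elements of $\mathbb W(R^\circ)[1/\pi[\varpi]]$ of norm at most $1$. Split the expansion of each summand into its terms with $i<0$ and its terms with $i\ge0$. Neither part has larger norm than the summand, and the coefficients with $i<0$ lie in $R^\circ$.

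Summing the two parts separately gives $x=y+z$, with $y\in B_s^+$ and $z\in\mathcal O(\mathcal Y_{[0,s]})$. The functions $z$ and $x-y$ glue to a function on $\mathcal Y_{[0,\infty)}$ that is moderate. It lies in $\mathbb W(R^\circ)$ by (1), so $x\in B_s^+$. ∎

### 4.2. $\mathrm{Bun}_G$ as a quotient

For $g\in G(B_s^+)$, the trivial $G$-torsor on $\mathcal Y_{[s,\infty)}$ with Frobenius $g\varphi$ descends to a $G$-bundle $\mathcal E_g$ on $X_T$. For $g=b\in G(\breve E)$ this is the usual bundle $\mathcal E_b$.

Let $\mathcal X(T)$ be the groupoid with objects $g\in G(\mathcal R(T))$, in which a morphism $g\to g'$ is an element $h\in G(\mathcal R(T))$ with $hg=g'\varphi(h)$. The rule $g\mapsto\mathcal E_g$ defines a map of presheaves $\mathcal X\to\mathrm{Bun}_G$.

**Proposition 4.2.1.** *The map $\mathcal X\to\mathrm{Bun}_G$ is a monomorphism.*

*Proof.* Let $g,g'\in G(B_s^+)$. An isomorphism $\mathcal E_g\to\mathcal E_{g'}$ is the same as an element $h\in G(\mathcal O(\mathcal Y_{[s,\infty)}))$ with $\varphi(h)=g'^{-1}hg$. For $s'\ge s$, such an element satisfies
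$$\|h\|_{qs'}=\|\varphi h\|_{s'}\le\|g'^{-1}\|_s\,\|g\|_s\,\|h\|_{s'}.$$
So its matrix entries are moderate, and $h\in G(B_s^+)$ by Lemma 4.1.2. This holds for all large $s$, so $\mathcal X(T)\to\mathrm{Bun}_G(T)$ is fully faithful. ∎

To prove surjectivity, we work over $\mathrm{Spa}\,C_0$ with $\varpi=\pi^\flat$. Put $\xi=\pi-[\varpi]$, and let $D\subset X_T$ be the image of $V(\xi)$. The $B_{\rm dR}^+$-Grassmannian $\mathrm{Gr}$ classifies pairs $(\mathcal E,\iota)$, where $\mathcal E$ is a $G$-bundle and $\iota$ is a trivialization away from $D$ that is meromorphic along $D$.

**Theorem 4.2.2.** *Let $C$ be a complete algebraically closed non-Archimedean field over $k$.*

1. ([SW20, §19.1], [FS21, Proposition III.3.1]) *The v-sheaf $\mathrm{Gr}$ is partially proper, hence separated, and $\mathrm{Gr}\to\mathrm{Bun}_G$ is v-surjective.*
2. ([FS21, Theorem III.2.2]) *Every $G$-bundle on $X_{\mathrm{Spa}\,C}$ is isomorphic to $\mathcal E_b$ for a unique $b\in B(G)$.*
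3. ([Ked20, Theorem 3.8], [Ans22, Theorem 1.1]) *The space $\mathcal Y_{[0,\infty]}=\mathrm{Spa}\,\mathbb W(O_C)\setminus V(\pi,[\varpi])$ has ring of functions $\mathbb W(O_C)$, and every $\mathcal G$-torsor on it is trivial.*

Kedlaya's theorem is stated for $E=\mathbb Q_p$. As noted in [GIZ25, §2], its proof applies to every $E$.

**Proposition 4.2.3.** *The map $\mathcal X\to\mathrm{Bun}_G$ is v-locally surjective.*

*Proof.* By Theorem 4.2.2(1), it suffices to treat bundles coming from maps $T\to\mathrm{Gr}$ with $T$ affinoid. Since $T$ is quasicompact, there is an $N$ that bounds the pole order of $\iota$ in the representation $G\subseteq\mathrm{SL}_n$. We construct a quasicompact v-sheaf over $\mathrm{Gr}$ that carries bundles of the form $\mathcal E_g$, and show that it meets every point of $T$.

Choose $\tau\in\mathbb W(O_{C_0})$, nonzero modulo $\pi$, with $\varphi(\tau)=\xi\tau$. It exists because its coefficients are found by successively solving monic equations over $O_{C_0}$. It is a unit on $\mathcal Y_{[0,s]}$ for small $s$, and
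$$\tau=\varphi^{-1}(\xi)\cdots\varphi^{-m}(\xi)\,\varphi^{-m}(\tau)$$
for all $m\geq1$. So its divisor on $\mathcal Y_{[0,\infty)}$ is $\sum_{m\ge1}V(\varphi^{-m}\xi)$, where $V(\varphi^{-m}\xi)\subset\mathcal Y_{[q^m,q^m]}$. Both $\xi$ and $\tau$ are units in $\mathbb W(C_0)$, and $\xi$ is a unit in $B_q^+$.

Define a v-sheaf $\mathcal H$ over $\mathrm{Spa}\,C_0$ by
$$\mathcal H(R,R^+)=\big\{(a,c)\in M_n(\mathbb W(R^\circ))^2:\ \varphi(a)=ca,\ \ \tau^{-N}a\in\mathcal G(\mathbb W(R))\big\}.$$
The conditions are equations in the Teichmüller coefficients of $a$ and $c$. So $\mathcal H$ is closed in $(\mathbb A^{\mathbb N})^\dagger\times\mathrm{Spa}\,C_0$, and hence quasicompact.

Given $(a,c)$, put $h=\tau^{-N}a$ and $g=h\varphi(h)^{-1}$. Then $g^{-1}=\xi^{-N}c$, so $g\in\mathcal G(\mathbb W(R^\circ)[1/\xi])$ defines an element of $G(B_q^+)$. The equation $h=g\varphi(h)$ makes $h$ a trivialization of $\mathcal E_g$ away from $D$, meromorphic along $D$. This defines a map $\mathcal H\to\mathrm{Gr}$.

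Since $\mathrm{Gr}$ is separated, $T\times_{\mathrm{Gr}}\mathcal H\to T$ is quasicompact. By [Sch17, Lemma 12.11], it is a v-cover once it is surjective on points. The $(C,C^+)$-points of $\mathcal H$ and $\mathrm{Gr}$ do not depend on $C^+$. So it remains to lift to $\mathcal H$ a point $(\mathcal E,\iota)\in\mathrm{Gr}(C,O_C)$ of pole order at most $N$.

Choose an isomorphism $\mathcal E\cong\mathcal E_b$. Then $\iota$ becomes a meromorphic $G$-valued function on $\mathcal Y_{(0,\infty)}$ with $\iota=b\varphi(\iota)$, and it is regular on $\mathcal Y_{(1,q)}$. Use it to glue the trivial $\mathcal G$-torsors on $\mathcal Y_{[0,q)}$ and $\mathcal Y_{(1,\infty]}$. The result is trivial by Theorem 4.2.2(3). So on $\mathcal Y_{(1,q)}$ we have
$$\alpha=\beta\iota,\qquad\text{for some }\alpha\in\mathcal G(\mathcal Y_{[0,q)})\text{ and }\beta\in\mathcal G(\mathcal Y_{(1,\infty]}).$$

Let $h$ be the meromorphic function equal to $\alpha$ on $\mathcal Y_{[0,q)}$ and to $\beta\iota$ on $\mathcal Y_{(1,\infty)}$. Then $a=\tau^Nh$ is regular on $\mathcal Y_{[0,\infty)}$ and invertible on $\mathcal Y_{[0,q)}$. So $c=\varphi(a)a^{-1}$ is regular on $\mathcal Y_{[0,q)}$. On $\mathcal Y_{(1,\infty)}$ it equals $\xi^N\varphi(\beta)b^{-1}\beta^{-1}$, which extends to $\mathcal Y_{(1,\infty]}$. Hence $c\in M_n(\mathbb W(O_C))$.

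Now $\varphi(a)=ca$ gives $\|a\|_{qs}\le\|a\|_s$, so $a\in M_n(\mathbb W(O_C))$ by Lemma 4.1.2(1). Thus $(a,c)\in\mathcal H(C,O_C)$, and $\beta$ identifies $(\mathcal E,\iota)$ with its image in $\mathrm{Gr}$. ∎

### 4.3. Construction of the functor

Propositions 4.2.1 and 4.2.3 and Theorem 2.1.1(1) give $\mathcal D(\mathrm{Bun}_G)=\mathcal D(\mathcal X)$. The reduction $g\mapsto\bar g$ of Lemma 4.1.1 is a homomorphism $G(\mathcal R)\to LG^\natural$ commuting with $\varphi$. It induces a map $\mathrm{sp}:\mathcal X\to\mathfrak B(G)^\natural$.

**Definition 4.3.1.** We let $\Psi$ be the composite
$$\mathrm{Shv}^!(\mathfrak B(G))\xrightarrow{\ \Theta\ }\mathcal D(\mathfrak B(G)^\natural)\xrightarrow{\ \mathrm{sp}^*\ }\mathcal D(\mathcal X)=\mathcal D(\mathrm{Bun}_G).$$
It is $\Lambda$-linear, symmetric monoidal and colimit preserving.

## 5. Local Langlands categories

We recall the known structure of each category. For each $b\in B(G)$, fix a representative $\dot b\in G(\breve E)$. It gives a point of both stacks, on which its $\varphi$-centralizer $G_b(E)$ acts by automorphisms. We write $\mathrm{Rep}(G_b(E))$ for the derived category of smooth representations, and $i_b$ and $j_b$ for the inclusions of the strata. Below, $H$ runs over the compact open pro-$p$ subgroups of $G_b(E)$.

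### 5.1. The analytic category

**Theorem 5.1.1** ([FS21, §III.2, Theorem V.1.1, Proposition V.2.2, Theorem V.4.1]).

1. *For $V$ finite convex, $\mathrm{Bun}_G^V$ is locally closed in $\mathrm{Bun}_G$.*
2. *The stalk $\dot b^*$, with its natural action, gives an equivalence $\mathcal D(\mathrm{Bun}_G^b)\simeq\mathrm{Rep}(G_b(E))$.*
3. *The objects $j_{b!}\,\text{c-Ind}_H^{G_b(E)}\Lambda$ are compact generators of $\mathcal D(\mathrm{Bun}_G)$.*

### 5.2. The schematic category

**Theorem 5.2.1** ([Zhu25, Theorems 1.1 and 1.2, Lemma 3.50, Proposition 3.51]).

1. *For $Z$ finite closed, $\mathfrak B(G)_Z\to\mathfrak B(G)$ is a pfp closed immersion. Each $i_b$ is an affine pfp immersion.*
2. *The stalk $\dot b^!$, with its natural action, gives an equivalence $\mathrm{Shv}^!(\mathfrak B(G)_b)\simeq\mathrm{Rep}(G_b(E))$.*
3. *The objects $F_{b,H}=i_{b*}\,\text{c-Ind}_H^{G_b(E)}\Lambda$ are compact generators of $\mathrm{Shv}^!(\mathfrak B(G))$.*
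4. *The map from the classifying stack of $H$ to $\mathfrak B(G)_b$ is ind-pfp finite, and $\text{c-Ind}_H^{G_b(E)}\Lambda$ is the pushforward of $\omega$ along it. By base change, its pullback to an affine scheme is a filtered colimit of objects $[f_*\Lambda]$ with $f$ finite and pfp.*

## 6. Proof of the equivalence

### 6.1. Full faithfulness

**Proposition 6.1.1.** *The functor $\mathrm{sp}^*:\mathcal D(\mathfrak B(G)^\natural)\to\mathcal D(\mathcal X)$ is fully faithful.*

*Proof.* Since $G$ is smooth and affine, Lemma 4.1.1 shows that $G(\mathcal R(T))\to LG^\natural(T)$ is surjective for every $T$. Let $\mathcal N$ be the kernel.

Choose an étale map from an affine neighbourhood of $1\in G$ to affine $d$-space over $E$, sending $1$ to $0$. By henselianity, it identifies $\mathcal N$ with $J^d$ as a presheaf of pointed sets. The map $(t,x)\mapsto[t]x$ contracts $J^d$. So, by Lemma 2.1.2,
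$$\mathcal D\big((LG^\natural)^m\big)\to\mathcal D\big(G(\mathcal R)^m\big)$$
is fully faithful for each $m\ge1$.

Now $\mathcal X$ is the colimit of the bar construction with terms $G(\mathcal R)^m$. Up to étale sheafification, $\mathfrak B(G)$ is the colimit of the one with terms $LG^m$. Hence $\mathrm{sp}^*$ is a limit of fully faithful functors. ∎

**Proposition 6.1.2.** *The stack $\mathfrak B(G)$ is good, and each $F_{b,H}$ is bounded below. Consequently, $\Psi$ is fully faithful on the objects $F_{b,H}$.*

*Proof.* By Theorem 3.3.1 and the bar construction, the first claim reduces to showing that $LG^m=L(G^m)$ is good. Replacing $G$ by $G^m$, we may take $m=1$.

The quotient $LG/L^+\mathcal G$ is a filtered union of separated pfp schemes ([PR08], [BS17, §9]). So $LG$ is a filtered union of schemes $Y$, each an étale locally trivial $L^+\mathcal G$-torsor over such a scheme. The group $L^+\mathcal G$ is covered by the open subschemes
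$$L^+U\cong U_k^{\rm perf}\times(\mathbb A^{\mathbb N})^d,$$
where $U\subseteq\mathcal G$ runs over affine opens that are étale over affine $d$-space.

Hence each $Y$ has an étale cover by an elementary scheme, and the terms of its Čech nerve are again elementary. By Theorem 3.3.1, $Y$ is good, and then so is $LG$.

Let $S\to\mathfrak B(G)$ be a map from an affine scheme. By Theorem 5.2.1(1) and (4) and base change, $F_{b,H}|_S$ is a filtered colimit of objects $[f_!\Lambda]$, where $f$ is a finite map followed by an immersion. Each $f_!\Lambda$ lies in degree $0$, so $F_{b,H}$ is bounded below.

The last assertion follows from these two and Proposition 6.1.1. ∎

### 6.2. Understanding $\Psi_V$ and $\Psi_b$

For $V$ finite convex, put $\mathcal X_V=\mathcal X\times_{\mathrm{Bun}_G}\mathrm{Bun}_G^V$. As in §4.3, $\mathcal D(\mathrm{Bun}_G^V)=\mathcal D(\mathcal X_V)$.

**Lemma 6.2.1.** *The map $\mathrm{sp}$ sends $\mathcal X_V$ into $\mathfrak B(G)_V^\natural$.*

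*Proof.* Let $g\in\mathcal X_V(T)$ and $x\in\pi_0T$. Over $C_x$ we have $\mathcal E_g\cong\mathcal E_{\dot b}$ for some $b\in V$. By Proposition 4.2.1, $g$ and $\dot b$ are $\varphi$-conjugate over $\mathcal R(\mathrm{Spa}\,C_x)$. So $\bar g$ has class $b$ at $\eta_x$.

Write $V=Z\setminus Z'$ with $Z'\subseteq Z$ finite closed. The preimage of $\mathfrak B(G)_Z$ in $\mathrm{Spec}\,\bar R$ is closed and contains every $\eta_x$. By Lemma 2.2.2(1), it is all of $\mathrm{Spec}\,\bar R$.

The preimage of $\mathfrak B(G)_{Z'}$ is cut out by the reductions of finitely many $f_1,\dots,f_m\in R^\circ$. It contains no $\eta_x$, so $\max_i|f_i(x)|=1$ for all $x$. The cover of $T$ by the rational subsets $\{|f_1|,\dots,|f_m|\le|f_i|\ne0\}$ splits. After passing to a clopen partition and reordering, we may therefore assume that $|f_1(x)|=1$ for all $x$. Then $f_1$ is a unit of $R^\circ$, and this preimage is empty. ∎

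We can now define $\Psi_V=\mathrm{sp}^*\circ\Theta_{\mathfrak B(G)_V}$.

**Proposition 6.2.2.** *For $V\subseteq W$ as in Theorem 1.2.2, we have $\Psi_V\,i^!\simeq j^*\,\Psi_W$ coherently, and $\Psi_W\,i_*\simeq j_!\,\Psi_V$. Moreover, $\Psi_b$ is the identity of $\mathrm{Rep}(G_b(E))$.*

*Proof.* The first formula, with its coherences, is the naturality of $\Theta$ and of pullback.

By base change, $i^!i_*F\simeq F$, and the $!$-restriction of $i_*F$ to any stratum outside $V$ vanishes. By the first formula, $\Psi_Wi_*F$ restricts to $\Psi_VF$ on $\mathrm{Bun}_G^V$ and has zero stalks elsewhere. Restriction $j^*$ is an equivalence on the complexes whose stalks vanish outside $\mathrm{Bun}_G^V$, with inverse $j_!$. This gives the second formula.

The map $\mathrm{sp}$ sends the point $\dot b$ of $\mathcal X$ to the point $\dot b$ of $\mathfrak B(G)^\natural$, compatibly with the action of $G_b(E)$. Naturality gives an equivariant isomorphism $\dot b^*\Psi_b\simeq\dot b^!$. So $\Psi_b$ is t-exact and is the identity on the heart.

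The category $\mathrm{Rep}(G_b(E))$ is generated by the compact projective objects $\text{c-Ind}_H^{G_b(E)}\Lambda$ of its heart. A colimit preserving functor is determined by its restriction to their finite direct sums. Hence $\Psi_b$ is the identity. ∎

### 6.3. The main theorem

*Proof of Theorem 1.2.1.* By Proposition 6.2.2,
$$\Psi(F_{b,H})\simeq j_{b!}\,\text{c-Ind}_H^{G_b(E)}\Lambda.$$
So, by Theorems 5.1.1(3) and 5.2.1(3), $\Psi$ takes a family of compact generators to a family of compact generators. It preserves colimits, and it is fully faithful on these generators by Proposition 6.1.2. Therefore it is an equivalence. ∎

*Proof of Theorem 1.2.2.* Take $W=B(G)$. We have $j_!\Psi_V\simeq\Psi i_*$, and the functors $j_!$, $\Psi$ and $i_*$ are fully faithful. So $\Psi_V$ is fully faithful.

By Proposition 6.2.2, its image contains the extension by zero of every object on every stratum of $\mathrm{Bun}_G^V$. Since $V$ is finite, excision shows that $\Psi_V$ is essentially surjective. The remaining assertions follow from Proposition 6.2.2 by passing to adjoints. ∎

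**Remark 6.3.1.** In [GHILZ26], Theorem 1.2.2(1) is also expressed as an equivalence of 2-functor formalisms on correspondences of finite convex sets. The formalisms given by $(i^!,i_*)$ and $(j^*,j_!)$ are Nagata, so they are determined by their pullback functors [DK24, Theorem 3.3]. The coherent family $(\Psi_V)$ therefore extends uniquely to an equivalence between them. Passing to left adjoints gives the version for $(i^*,i_!)$ and $(j^\flat,j_\sharp)$.

Theorem 1.2.2 also shows that $\Psi$ matches all subcategories and t-structures defined through the stratum functors. In particular, it matches admissible objects with universally locally acyclic ones, and the perverse t-structure on either side with the exotic one on the other.
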